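\documentclass[11pt]{article}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal{A}}

\title{Proper Agnostic Learning of Hierarchical Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show how to fit a polynomial function of unknown polynomial features to arbitrary data on $n$-dimensional Gaussian space. For any constant degree model with $m$ unknowns, such as a sum of powers of quadratics or a polynomial neural network, we find parameters whose $L^2$ error is within a factor of $1+\eps$ of optimal in time $\poly(n,m/\eps)+2^{\poly(m/\eps)}$. No genericity, separation or norm assumptions are needed. If the hypothesis may use $\poly(m/\eps)$ features, the same error is achieved in time $\poly(n,m/\eps)$.
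\end{abstract}

\section{Introduction}
\subsection{Background}

A hierarchical polynomial is a function of the form $g(u_1(x),\ldots,u_m(x))$, where the features $u_i$ are low degree polynomials on $\R^n$ and the link $g$ is also a polynomial. Neural networks with polynomial activations have this form \cite{lss}, and hierarchical polynomials with nonlinear features are a standard test case in the theory of deep learning \cite{wnl,fwnl}. The special case of a sum of powers $\sum_i w_iu_i^e$ has a literature of its own. It generalizes symmetric tensor decomposition, it is a basic class of depth four arithmetic circuits, and for quadratic $u_i$ it describes the moments of a mixture of centered Gaussians \cite{ghk,gks}.

Learning such a function as an unstructured polynomial is just linear regression. Finding the features is much harder. The objective is not convex, the features need not be identifiable, and a good fit may require very large features whose contributions almost cancel. Known algorithms avoid these difficulties by assuming that the features are generic, that the data are exact, or both.

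Garg, Kayal and Saha \cite{gks} asked for a noise tolerant algorithm for sums of powers. Such algorithms have since been found for random features \cite{bhkx} and under conditioning assumptions \cite{cgkms}. This leaves the agnostic problem, in which nothing is assumed about the features or the noise, and the goal is to do nearly as well as the best function in the model. We solve this problem under the Gaussian distribution for every model of constant degree.

\subsection{Our Results}

We first say precisely what is being fit.

\begin{definition}[Model]
Let $1\leq d\leq D$. A \emph{model} with $m$ unknowns, feature degree $d$ and degree $D$ consists of integers $0\leq d_1,\ldots,d_m\leq d$ and a polynomial $g\in\Q[z_1,\ldots,z_m]$ whose monomials $z^\beta$ all satisfy $\sum_i\beta_i\leq D$ and $\sum_i\beta_id_i\leq D$. A tuple $u=(u_1,\ldots,u_m)$ of real polynomials on $\R^n$ is \emph{admissible} if $\deg(u_i)\leq d_i$ for all $i$. For a function $y$ we let
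$$
\opt(y)=\inf_{u\textrm{ admissible}}\|g(u)-y\|_2,\qquad\textrm{where }\|f\|_2^2=\E_{x\sim N(0,I)}[f(x)^2].
$$
\end{definition}

Unknowns with $d_i=0$ are scalar weights. The definition therefore covers weighted sums of powers, links with unknown coefficients, and polynomial networks of constant depth. The choice $g=z_1z_2$ gives approximate factorization.

Throughout, $D$ is a constant, on which the notations $O(\cdot)$ and $\poly(\cdot)$ may depend. The infimum above need not be attained, so we allow an additive error $\eta$. Running times omit a factor polynomial in $L+\log(n/\eta)$, where $L$ bounds the bit length of the input coefficients when written over a common denominator. In particular, $\eta$ may be exponentially small in the following theorem.

\begin{theorem}\label{mainTheorem}
There is an algorithm that is given a model, parameters $\eps,\eta\in(0,1)$, and query access to an arbitrary rational polynomial $y$ of degree at most $D$, and that with probability at least $3/4$ returns an admissible $\hat u$ with
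$$
\|g(\hat u)-y\|_2\leq(1+\eps)\opt(y)+\eta.
$$
It makes $n^d\poly(m/\eps)$ queries and runs in time $n^{d+1}\poly(m/\eps)+2^{\poly(m/\eps)}$.
\end{theorem}

Thus for fixed $\eps$ the time is polynomial even when $m$ is a small power of $\log n$. The number of queries scales with the size $n^d$ of one feature, and not with the size $n^D$ of $y$. Allowing more features removes the exponential term.

\begin{theorem}\label{wideTheorem}
In the same setting, there is an algorithm running in time $n^{d+1}\poly(m/\eps)$ that with probability at least $3/4$ returns a tuple $w$ of $\poly(m/\eps)$ polynomials of degree at most $d$ and a polynomial $\hat g$ of degree at most $D$ with
$$
\|\hat g(w)-y\|_2\leq(1+\eps)\opt(y).
$$
If the model is a weighted sum of $e$-th powers, then $\hat g(w)$ can be taken to be a weighted sum of $\poly(m/\eps)$ $e$-th powers of polynomials of degree at most $d$.
\end{theorem}

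Theorem \ref{mainTheorem} also gives a proper agnostic learner from random examples.

\begin{corollary}\label{learningCorollary}
Let $(x,\ell)$ be a random example with $x\sim N(0,I)$ and $\E[\ell^4]\leq1$. Using $O(n^D/\eta^2)$ examples and time $\poly(n,m,1/\eps,1/\eta)+2^{\poly(m/\eps)}$, one can find with probability at least $2/3$ an admissible $\hat u$ with
$$
\E[(g(\hat u(x))-\ell)^2]^{1/2}\leq(1+\eps)\inf_u\E[(g(u(x))-\ell)^2]^{1/2}+\eta.
$$
If $\E[\ell\mid x]=g(u^*(x))$ for an admissible $u^*$, then moreover $\|g(\hat u)-g(u^*)\|_2\leq\eta$, even for $\eps=1/2$.
\end{corollary}

Finally, for other product distributions we obtain an approximation factor that does not depend on the dimension.

\begin{theorem}\label{productTheorem}
Fix a distribution $\mu$ on $\R$ with infinite support whose moments are finite and rational. If $N(0,I)$ is replaced by $\mu^n$, then Theorem \ref{mainTheorem} holds with $2^{\poly(m)}$ in place of $1+\eps$ and $\poly(m)$ in place of $\poly(m/\eps)$. The implied constants now also depend on $\mu$.
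\end{theorem}

\subsection{Comparison with Prior Work}

For sums of powers, \cite{gks} recovers non-degenerate features from exact data. Bafna, Hsieh, Kothari and Xu \cite{bhkx} tolerate inverse polynomial noise when the features are random, and the error bounds of Chandra et al.\ \cite{cgkms} depend on singular values of the instance. These algorithms recover many more features than Theorem \ref{mainTheorem} can afford, but they say nothing about worst case instances. Worst case algorithms for exact data are known for linear features \cite{bsv,psv}. Kaplan, Shpilka and Tal \cite{kst} recently gave one for $r$ features of degree $d$ when the exponent exceeds $(r+1)^4d$. Bik, Draisma, Eggermont and Snowden \cite{bdes} observe that exact preimages under any fixed polynomial transformation of tensors can be found in polynomial time. Even for a sum of two cubes of quadratics, we know of no published polynomial time algorithm whose error is always within a constant factor of $\opt$.

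In learning theory, Chen and Meka \cite{cm} learn non-degenerate polynomials of a few linear features from noiseless examples. Nonlinear features are treated in \cite{wnl,fwnl} under structural assumptions on the features and the link. These papers need fewer random examples than Corollary \ref{learningCorollary}, but they are not agnostic. The proper agnostic learners of \cite{dkktz,tv} allow non-polynomial links. However, their features are linear, and their running time is exponential in the inverse of the additive error.

The guarantees closest in form to ours are those of Song, Woodruff and Zhong \cite{swz} and Mahankali, Woodruff and Zhang \cite{mwz}, who give relative error algorithms for CP, Tucker and tensor train approximation. Their models are linear in each block of unknowns, which excludes powers. Their error is measured in the Frobenius norm, which can differ from the $L^2$ norm by a power of $n$, as it does for the polynomial $|x|^2$.

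\subsection{Techniques}

The algorithm is short. It expands $y$ in Taylor series at $\poly(m/\eps)$ random points and keeps the homogeneous terms of degree at most $d$. It expands these again at the same points, and so on. It then optimizes over features that are polynomials in the resulting forms. All of the work lies in showing that this small search space contains a nearly optimal solution. As in \cite{swz}, we start from a good solution, modify one unknown at a time, and leave the final search to a solver for polynomial inequalities.

To see why Taylor terms help, suppose that $y=q^2+\xi$, where $q$ is quadratic and $\xi$ is noise. The quadratic term of $y$ at a point $x$ is the sum of $2q(x)$ times the leading form of $q$, the square of a linear form, and a term that is typically of size $O(\|\xi\|_2)$. So we can trade an unknown of degree two for one of degree one. In tensor language this is the random contraction used by Kane \cite{kane} to recover a matrix from its symmetrized square, which was extended in \cite{bdjkkv}. An exact elimination of the same kind underlies Draisma's theorem on polynomial functors \cite{draisma}.

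In general the residual is a polynomial $F(q)$ in the unknown $q$, and its derivative $F'(q)$ may be tiny. The estimate of $q$ obtained in this way is then useless. We instead apply the argument to the derivative $F^{(k-1)}$ for which $\|F^{(k-1)}(q)\|_2/\|F^{(k)}(q)\|_2$ is smallest. The estimate may still be far from $q$, but substituting it for $q$ increases the residual by only a constant factor. This is why no condition numbers appear.

To replace the constant by $1+\eps$, we split the error of the estimate into a structured part, which we keep, and a regular part. We show that the regular part behaves like a Gaussian independent of everything else in the problem. Replacing it by its best constant value then costs almost nothing. Each step creates new unknowns, but they have lower degree, and there are only $d$ degrees to pass through.

\subsection{Structure of the Paper}

Section \ref{backgroundSec} collects notation and standard tools. Section \ref{roughSec} eliminates one unknown at the cost of a constant factor, and Section \ref{refineSec} brings this factor close to $1$. Section \ref{eliminationSec} eliminates all of the unknowns. The results stated above are proved in Section \ref{combineSec}, and Section \ref{conclusionsSec} lists some remaining questions.

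\section{Background}\label{backgroundSec}

\subsection{Notation}

A \emph{form} is a homogeneous polynomial on $\R^n$. We write $R_j$ for the forms of degree $j$, $P_j$ for the polynomials of degree at most $j$, and $[p]_j$ for the degree $j$ part of $p$. A form is \emph{reducible} if it is zero or a product of two forms of positive degree. On $R_j$ we use the Bombieri inner product
$$
\Big\langle\sum_\beta v_\beta x^\beta,\sum_\beta w_\beta x^\beta\Big\rangle=\sum_\beta\beta!\,v_\beta w_\beta,
$$
with norm $\|\cdot\|_B$. Expectations are over $x\sim N(0,I)$ unless we say otherwise.

For a set $S$ of forms, $\cA(S)$ is the algebra generated by $S$ and the constants. Since the generators are homogeneous, $\cA(S)\cap P_j$ is spanned by the products of elements of $S$ of total degree at most $j$, including the empty product.

\subsection{Taylor Forms}

For a polynomial $f$ and a point $x\in\R^n$, define $\tau_x^jf\in R_j$ by $f(x+z)=\sum_j(\tau_x^jf)(z)$. Thus $\tau^0_xf=f(x)$, and $\tau_x^jp=[p]_j$ for all $p\in P_j$. We have the product rule
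\begin{equation}\label{productRule}
\tau_x^j(f_1\cdots f_r)=\sum_{j_1+\cdots+j_r=j}(\tau_x^{j_1}f_1)\cdots(\tau_x^{j_r}f_r).
\end{equation}

Let $X$ be a finite set of points and $S$ a set of forms with degrees between $1$ and $d$. We let $S^X$ be the closure of $S$ under the maps $f\mapsto\tau_x^if$ for $x\in X$ and $1\leq i<\deg(f)$, with zero forms discarded. A sequence of such maps uses each value of $i$ at most once, so
\begin{equation}\label{closureSize}
|S^X|\leq|S|(|X|+1)^d.
\end{equation}
Equation \eqref{productRule} shows that
\begin{equation}\label{closureProperty}
\tau_x^jf\in\cA(S^X)\qquad\textrm{for all }f\in\cA(S),\ x\in X\textrm{ and }j\geq0.
\end{equation}

\subsection{Hermite Polynomials}

We use Gaussian hypercontractivity (see \cite{odonnell}). The vector valued statement follows from the scalar one by Minkowski's inequality.

\begin{fact}\label{hyperFact}
Let $f$ be a polynomial of degree at most $k$ with values in a Euclidean space. For $p\geq2$ we have $\E[|f|^p]^{1/p}\leq(p-1)^{k/2}\E[|f|^2]^{1/2}$.
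\end{fact}

With H\"older's inequality, this gives $\|f_1\cdots f_r\|_2=O(\prod_i\|f_i\|_2)$ whenever $r$ and the degrees are $O(1)$.

For $h=\sum_\beta h_\beta x^\beta\in R_j$, let $H(h)=\sum_\beta h_\beta\mathrm{He}_\beta$, where $\mathrm{He}_\beta$ is the product of the monic Hermite polynomials $\mathrm{He}_{\beta_i}(x_i)$.

\begin{lemma}\label{HermiteLemma}
Let $h\in R_j$ and $f\in P_k$. Then:
\begin{enumerate}
\item $H(h)-h\in P_{j-1}$ and $\|H(h)\|_2=\|h\|_B$.
\item $\E[\|\tau_x^jf\|_B^2]\leq2^k\|f\|_2^2$.
\item $\E[H(h)f]=\E[\langle h,\tau_x^jf\rangle]$.
\item $\|vw\|_B=O(\|v\|_B\|w\|_B)$ for forms $v,w$ of degree $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\mathrm{He}_\beta$ are orthogonal with squared norm $\beta!$, which gives the first claim. For the second, write $f=\sum_\alpha f_\alpha\mathrm{He}_\alpha$ and use $\partial^\beta\mathrm{He}_\alpha=\frac{\alpha!}{(\alpha-\beta)!}\mathrm{He}_{\alpha-\beta}$ to get
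$$
\E[\|\tau_x^jf\|_B^2]=\sum_{|\beta|=j}\frac{\|\partial^\beta f\|_2^2}{\beta!}=\sum_\alpha\binom{|\alpha|}{j}\alpha!f_\alpha^2\leq2^k\|f\|_2^2.
$$
The third follows from the integration by parts formula $\E[\mathrm{He}_\beta f]=\E[\partial^\beta f]$ and the identity $\langle h,\tau_x^jf\rangle=\sum_\beta h_\beta\partial^\beta f(x)$. For the last, $H(vw)$ is the top Hermite component of $H(v)H(w)$. Hence $\|vw\|_B\leq\|H(v)H(w)\|_2=O(\|v\|_B\|w\|_B)$.
\end{proof}

\subsection{Sampling}

To keep all computations rational, we fix a finitely supported distribution $\nu$ on $\Q$, with rational probabilities, whose first $4D$ moments are those of $N(0,1)$. To see that one exists, observe that a nonzero nonnegative polynomial has positive Gaussian expectation. The Gaussian moment vector is therefore interior to the convex hull of the curve $(t,t^2,\ldots,t^{4D})$. It is then a convex combination of finitely many rational points of the curve, and since it is rational, the weights can be taken rational.

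By \emph{random points} we always mean independent samples from $\nu^n$. A polynomial of degree at most $4D$ has the same mean at a random point as at a Gaussian one.

\begin{lemma}\label{samplingLemma}
Let $v$ be a polynomial of degree at most $D$ with values in a Euclidean space, let $s=\E[|v|^2]$, and let $x_1,\ldots,x_N$ be random points. For any $\delta>0$, with probability $1-O(1/(\delta^2N))$,
$$
\Big|\frac1N\sum_t|v(x_t)|^2-s\Big|\leq\delta s\qquad\textrm{and}\qquad\Big\|\frac1N\sum_tv(x_t)v(x_t)^T-\E[vv^T]\Big\|_F\leq\delta s.
$$
\end{lemma}
\begin{proof}
Each left hand side has mean square at most $\E[|v|^4]/N$, which is $O(s^2/N)$ by Fact \ref{hyperFact}. Now apply Markov's inequality.
\end{proof}

\subsection{Polynomial Optimization}

The only exponential step of the algorithm is the following (see \cite{renegar} and \cite[Chapter 13]{bpr}).

\begin{fact}\label{solverFact}
Let $Q$ be a polynomial of degree $O(1)$ in $k$ variables with rational coefficients of bit length $B$. In time $\poly(B)2^{\poly(k)}$ one can decide whether $Q$ takes a negative value on $\R^k$, and if so find a rational point at which it does.
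\end{fact}

\section{A Rough Estimate of One Unknown}\label{roughSec}

In this section and the next we fix $1\leq j\leq d$ and an expression
$$
F(T)=\sum_{k}b_kT^k,\qquad b_k\in P_{D-kj},
$$
where $k$ ranges over $0\leq k\leq D/j$. It will be the residual $g(u)-y$, viewed as a function of one unknown of degree $j$. We write $F^{(k)}$ for the $k$-th derivative in $T$. If $p\in P_j$, then every $F^{(k)}(p)$ lies in $P_D$.

Our aim is to replace the unknown by a polynomial whose degree $j$ part has the following shape.

\begin{definition}
A form in $R_j$ is \emph{$(X,s)$-simple} if it is the sum of $s$ reducible forms and a linear combination of the forms $\tau_x^jb_k$ with $x\in X$ and $k\geq0$.
\end{definition}

Any linear combination of an $(X,s)$-simple form and an $(X',s')$-simple form is $(X\cup X',s+s')$-simple.

\begin{lemma}\label{chainLemma}
For all $p\in P_j$, $k\geq0$ and $x\in\R^n$, the form
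$$
\tau_x^j\big(F^{(k)}(p)\big)-\big(F^{(k+1)}(p)\big)(x)\cdot[p]_j
$$
is $(\{x\},O(1))$-simple.
\end{lemma}
\begin{proof}
The polynomial $F^{(k)}(p)$ is a linear combination of the products $b_ip^{i-k}$. Expand each by \eqref{productRule}. The terms that place all of the degree $j$ on $b_i$ are multiples of $\tau_x^jb_i$. The terms that place all of it on one copy of $p$ add up to $(F^{(k+1)}(p))(x)\cdot[p]_j$. Each of the $O(1)$ remaining terms has at least two factors of positive degree, and so is reducible.
\end{proof}

\begin{proposition}\label{roughProp}
Let $q\in R_j$ and let $X$ consist of $N$ random points. With probability $1-O(1/N)$ there is an $h\in R_j$ for which $a=q-H(h)$ has the following properties:
\begin{enumerate}
\item $[a]_j$ is $(X,O(N))$-simple.
\item $\|F(a)\|_2=O(\|F(q)\|_2)$, and $\|h\|_B^k\,\|F^{(k)}(a)\|_2=O(\|F(q)\|_2)$ for all $k\geq1$.
\end{enumerate}
\end{proposition}
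\begin{proof}
Let $c_k=\|F^{(k)}(q)\|_2$. If $c_k=0$ for all $k\geq1$, then $F$ does not depend on $T$ and we take $h=q$. Otherwise let
$$
r=\min\{c_{k-1}/c_k:k\geq1,\ c_k>0\}.
$$
For every $k\geq1$ we have $c_kr\leq c_{k-1}$, whether or not $c_k=0$. By induction,
\begin{equation}\label{radiusEquation}
c_kr^k\leq c_0\qquad\textrm{for all }k\geq1.
\end{equation}

Let $i$ be an index attaining the minimum. Write $x_1,\ldots,x_N$ for the points of $X$ and set
$$
\lambda_t=\big(F^{(i)}(q)\big)(x_t),\qquad w_t=\tau_{x_t}^j\big(F^{(i-1)}(q)\big).
$$
By Lemma \ref{samplingLemma} and part 2 of Lemma \ref{HermiteLemma}, with probability $1-O(1/N)$ we have $\sum_t\lambda_t^2\geq Nc_i^2/2$ and $\sum_t\|w_t\|_B^2=O(Nc_{i-1}^2)$. Assume this, and define
$$
h=\frac{\sum_t\lambda_tw_t}{\sum_t\lambda_t^2}.
$$
By Lemma \ref{chainLemma} each $\lambda_tq-w_t$ is $(\{x_t\},O(1))$-simple. The first property follows because
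$$
[a]_j=q-h=\frac{\sum_t\lambda_t(\lambda_tq-w_t)}{\sum_t\lambda_t^2}.
$$

For the second property, Cauchy--Schwarz gives $\|h\|_B^2\leq\sum_t\|w_t\|_B^2/\sum_t\lambda_t^2=O(r^2)$. Hence $\|H(h)\|_2=O(r)$. Taylor's formula in $T$ reads
$$
F^{(k)}(a)=\sum_{l\geq0}F^{(k+l)}(q)\,(-H(h))^l/l!.
$$
By Fact \ref{hyperFact} we get $\|F^{(k)}(a)\|_2=O(c_k+\sum_{l\geq1}c_{k+l}r^l)$ for all $k\geq0$. Both bounds now follow from \eqref{radiusEquation} and $\|h\|_B=O(r)$.
\end{proof}

\section{Refining the Estimate}\label{refineSec}

We next correct $a$ by adding back the part of $h$ that matters. The part that does not matter will satisfy the following condition, which is vacuous when $j=1$.

\begin{definition}
A form $h\in R_j$ is \emph{$\zeta$-regular} if $|\langle h,vw\rangle|\leq\zeta\|v\|_B\|w\|_B$ for all forms $v,w$ whose degrees are positive and sum to $j$.
\end{definition}

Regularity is achieved by the greedy argument of Frieze and Kannan \cite{fk}.

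\begin{lemma}\label{regularityLemma}
Let $h_0\in R_j$ have $\|h_0\|_B=1$, let $U_0\subseteq R_j$ be a subspace, and let $\zeta\in(0,1)$. There is a subspace $U$, spanned by $U_0$ and $O(\zeta^{-2})$ reducible forms, such that the component of $h_0$ orthogonal to $U$ is $\zeta$-regular.
\end{lemma}
\begin{proof}
Start from $U=U_0$. If the orthogonal component $h$ is not regular, add a violating product $vw$ to $U$. This decreases $\|h\|_B^2$ by at least $\langle h,vw\rangle^2/\|vw\|_B^2$, which is $\Omega(\zeta^2)$ by part 4 of Lemma \ref{HermiteLemma}. The process therefore stops after $O(\zeta^{-2})$ steps.
\end{proof}

It is known that $H(h)$ is nearly Gaussian when $h$ is regular \cite{np,ds}, and that small contractions imply near independence \cite{nr}. We need only a statement about moments, which has a direct proof.

\begin{lemma}\label{independenceLemma}
Let $h\in R_j$ be $\zeta$-regular with $\sigma=\|h\|_B\leq1$. Let $\Psi$ be a product of $O(1)$ polynomials $\psi_i\in P_D$, each satisfying $\|\psi_i\|_2=O(1)$ and $\E[\langle h,\tau_x^j\psi_i\rangle^2]=O(\zeta^2)$. Then for integers $0\leq b=O(1)$,
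$$
\E[\Psi H(h)^b]=\E[\Psi]\,\E_{t\sim N(0,\sigma^2)}[t^b]+O(\zeta).
$$
\end{lemma}
\begin{proof}
Let $M_b=\E[\Psi H(h)^b]$ and $M_{-1}=0$. By part 3 of Lemma \ref{HermiteLemma},
$$
M_{b+1}=\E\big[\langle h,\tau_x^j(\Psi H(h)^b)\rangle\big].
$$
We expand by \eqref{productRule}, treating each $\psi_i$ and each copy of $H(h)$ as a factor. There are three kinds of terms.
\begin{itemize}
\item All of the degree falls on a copy of $H(h)$. Since $\tau_x^jH(h)=h$, these terms contribute $b\sigma^2M_{b-1}$ in total.
\item All of the degree falls on some $\psi_i$. The term is the expectation of $\langle h,\tau_x^j\psi_i\rangle$ times the product of the other factors. By Cauchy--Schwarz and Fact \ref{hyperFact} it is $O(\zeta)$.
\item At least two factors receive positive degree. By regularity and part 4 of Lemma \ref{HermiteLemma}, the integrand is at most $O(\zeta)$ times the product of the Bombieri norms of the Taylor forms involved. This product has expectation $O(1)$ by H\"older's inequality, Fact \ref{hyperFact} and part 2 of Lemma \ref{HermiteLemma}.
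\end{itemize}
Hence $M_{b+1}=b\sigma^2M_{b-1}+O(\zeta)$. The moments of $N(0,\sigma^2)$ satisfy this recurrence with no error term, and $M_0=\E[\Psi]$. The lemma follows by induction on $b$.
\end{proof}

\begin{proposition}\label{refineProp}
Let $q\in R_j$ and $\theta\in(0,1)$. Let $X$ consist of $2N$ random points, where $N$ is a sufficiently large constant multiple of $\theta^{-5}$. With probability at least $1-\theta$ there is a $q'\in P_j$ such that $[q']_j$ is $(X,O(N))$-simple and
$$
\|F(q')\|_2\leq(1+\theta)\|F(q)\|_2.
$$
\end{proposition}
\begin{proof}
Apply Proposition \ref{roughProp} with the first $N$ points to obtain $h$ and $a$. This fails with probability at most $\theta/2$. If $h=0$ or $F(q)=0$, then $q'=a$ suffices. Otherwise we rescale $F$ so that $\|F(q)\|_2=1$, which does not change the set of simple forms. Put
$$
\rho=\|h\|_B,\qquad h_0=h/\rho,\qquad f_k=\rho^kF^{(k)}(a)/k!.
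$$
Then $f_k\in P_D$ and $\|f_k\|_2=O(1)$. Furthermore,
\begin{equation}\label{rescaledEquation}
q=a+\rho H(h_0),\qquad\textrm{and}\qquad F(a+\rho p)=\sum_kf_kp^k\quad\textrm{for every polynomial }p.
\end{equation}

Let $\zeta$ be a sufficiently small constant multiple of $\theta$. Let $U_0$ be the span of the forms $\tau_x^jf_k$, taken over all $k$ and over the last $N$ points $x$. These points are independent of the $f_k$. We may therefore apply Lemma \ref{samplingLemma} with $\delta=\zeta^2$ to each of the maps $x\mapsto\tau_x^jf_k$, with total failure probability $O(1/(\zeta^4N))\leq\theta/2$. The empirical second moment matrices vanish on $U_0^\perp$. It follows that
\begin{equation}\label{orthogonalEquation}
\E[\langle v,\tau_x^jf_k\rangle^2]=O(\zeta^2)\qquad\textrm{for all $k$ and all }v\perp U_0\textrm{ with }\|v\|_B\leq1.
\end{equation}

Take $U$ from Lemma \ref{regularityLemma}, and write $h_0=h_1+h_2$ with $h_1\in U$ and $h_2\perp U$. Both parts have norm at most $1$, and $h_2$ is $\zeta$-regular. We claim that Lemma \ref{independenceLemma} applies to $h_2$ and to each product $\Psi=f_kf_{k'}H(h_1)^i$ with $i\leq2D$. The factors $f_k$ satisfy its hypothesis by \eqref{orthogonalEquation}. The factors $H(h_1)$ do so because $\langle h_2,\tau_x^jH(h_1)\rangle=\langle h_2,h_1\rangle=0$.

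Let $t\sim N(0,\|h_2\|_B^2)$ be independent of $x$. Expanding \eqref{rescaledEquation} and applying the lemma to each of the $O(1)$ terms, we find
\begin{align*}
1=\|F(q)\|_2^2&=\E\Big[\Big(\sum_kf_k\,(H(h_1)+H(h_2))^k\Big)^2\Big]\\
&=\E_t\,\E\Big[\Big(\sum_kf_k\,(H(h_1)+t)^k\Big)^2\Big]+O(\zeta)\\
&=\E_t\big[\|F(a+\rho H(h_1)+\rho t)\|_2^2\big]+O(\zeta).
\end{align*}
So for some real number $t$, the polynomial $q'=a+\rho H(h_1)+\rho t$ satisfies $\|F(q')\|_2^2\leq1+O(\zeta)\leq1+\theta$.

It remains to examine $[q']_j=[a]_j+\rho h_1$. By Lemma \ref{chainLemma}, each of the $O(N)$ forms spanning $U_0$ is a multiple of $[a]_j$ plus an $(X,O(1))$-simple form. The space $U$ has $O(\zeta^{-2})=O(N)$ further generators, all reducible. Thus $[q']_j$ is a multiple of $[a]_j$ plus an $(X,O(N))$-simple form. Since $[a]_j$ is itself $(X,O(N))$-simple, so is $[q']_j$.
\end{proof}

\section{Eliminating All of the Unknowns}\label{eliminationSec}

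We now return to the model $g$ and the input $y\in P_D$. For a finite set of points $X$, let
$$
K_X=\{\tau_x^jy:x\in X,\ 1\leq j\leq d\}^X.
$$
These are the forms that the algorithm will compute. By \eqref{closureSize} there are $\poly(|X|)$ of them.

\begin{proposition}\label{structureProp}
For $\eps\in(0,1)$ there is an $s=\poly(m/\eps)$ for which the following holds. If $X$ consists of $s$ random points, then with probability at least $9/10$,
$$
\inf\{\|g(u)-y\|_2:u\textrm{ admissible},\ u_1,\ldots,u_m\in\cA(K_X)\}\leq(1+\eps)\opt(y).
$$
\end{proposition}
\begin{proof}
It suffices to prove this with $\|g(u^*)-y\|_2$ in place of $\opt(y)$, for an arbitrary admissible $u^*$. Indeed, as this quantity decreases to $\opt(y)$, the corresponding events decrease to the event in the statement.

We reveal the random points in blocks and write $X$ for those revealed so far. We maintain an admissible $u$ and a finite set $Z$ of forms of positive degree such that
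\begin{equation}\label{invariantEquation}
u_1,\ldots,u_m\in\cA(K_X\cup Z).
\end{equation}
Initially $u=u^*$, the set $X$ is empty, and $Z$ consists of the homogeneous parts of positive degree of the $u_i^*$. There are phases $j=d,d-1,\ldots,1$. At the start of phase $j$, the set $Z$ will have at most $M_j$ elements, all of degree at most $j$. Here $M_d=md$ and the other $M_j$ are specified below. Each step of phase $j$ removes one form of degree $j$ from $Z$.

\medskip\noindent\textbf{One step.} Let $q\in Z$ have degree $j$ and let $Z'=Z\setminus\{q\}$. Since the generators in \eqref{invariantEquation} are homogeneous, we can write
$$
u_i=\sum_{0\leq k\leq d_i/j}b_{ik}q^k,\qquad b_{ik}\in\cA(K_X\cup Z')\cap P_{d_i-kj}.
$$
Define $u_i(T)=\sum_kb_{ik}T^k$, so that $u(p)$ is admissible for every $p\in P_j$. Let
$$
F(T)=g(u(T))-y=\sum_kb_kT^k.
$$
The condition on the monomials of $g$ gives $b_k\in P_{D-kj}$. Moreover $b_0+y$ and the $b_k$ with $k\geq1$ lie in $\cA(K_X\cup Z')$.

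Apply Proposition \ref{refineProp} with $\theta_j=\eps/(10dM_j)$ and a fresh block $X'$ of $O(\theta_j^{-5})$ points. Except with probability $\theta_j$, we obtain a $q'$ such that replacing $u$ by $u(q')$ multiplies the error by at most $1+\theta_j$. By \eqref{closureProperty} and the definition of $K_{X\cup X'}$,
$$
\tau_x^jb_k\in\cA\big(K_{X\cup X'}\cup(Z')^{X'}\big)\qquad\textrm{for all }x\in X'\textrm{ and all }k.
$$
Let $Y$ consist of the two factors of each reducible form in the simple representation of $[q']_j$, together with the forms $[q']_i$ for $1\leq i<j$. This is a set of $O(\theta_j^{-5})$ forms of degree less than $j$. We replace $u$ by $u(q')$, $X$ by $X\cup X'$, and $Z$ by $(Z')^{X'}\cup Y$. Then \eqref{invariantEquation} holds again. The only forms of degree $j$ in the new $Z$ are those of $Z'$.

\medskip\noindent\textbf{Counting.} Phase $j$ has at most $M_j$ steps. It therefore uses a set $X_j$ of $O(M_j\theta_j^{-5})$ points. Let $S$ be the union of the set $Z$ at the start of the phase and all of the sets $Y$ created during it. Then $|S|=O(M_j\theta_j^{-5})$, and $Z\subseteq S^{X_j}$ throughout the phase. By \eqref{closureSize} we may take
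$$
M_{j-1}=O\big((M_j\theta_j^{-5})^{d+1}\big)=O\big((M_j/\eps)^{6(d+1)}\big).
$$
As there are only $d$ phases, every $M_j$ is $\poly(m/\eps)$, and so is the total number of points used. Any unused points only enlarge $K_X$.

After phase $1$ the set $Z$ is empty. The probability that some step failed is at most $\sum_jM_j\theta_j=\eps/10$. If none did, the error has been multiplied by at most $\prod_j(1+\theta_j)^{M_j}\leq\exp(\eps/10)\leq1+\eps$.
\end{proof}

\section{Putting Everything Together}\label{combineSec}

In the proofs of the first two theorems we assume that $\eps\leq1/2$ and obtain a factor of $1+O(\eps)$. Dividing $\eps$ by a constant then gives the stated bounds.

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
The algorithm draws $X$ as in Proposition \ref{structureProp} and computes $K_X$. For $j\leq d$, each coefficient of $\tau_x^jy$ is determined by the restriction of $y$ to an affine subspace through $x$ spanned by at most $d$ coordinate directions. Such a restriction can be interpolated from $(D+1)^d$ queries, so each point of $X$ costs $O(n^d)$ queries. The rest of $K_X$ is computed from these forms with no further queries.

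Let $W_j=\cA(K_X)\cap P_j$. For $j\leq D$ this space is spanned by an explicit list of $\poly(m/\eps)$ products. The tuples considered in Proposition \ref{structureProp} are exactly those with $u_i\in W_{d_i}$. We write them as $u_c$, where the vector $c$ holds the $\poly(m/\eps)$ coefficients of the $u_i$ with respect to these lists.

Every residual $g(u_c)-y$ lies in the space $V=W_D+\R y$, which has dimension $\kappa\leq\poly(m/\eps)$. The algorithm draws $N$ fresh random points $x_1,\ldots,x_N$, where $N=\poly(m/\eps)$ is at least a large constant times $\kappa^2/\eps^2$, and queries $y$ at each of them. Apply Lemma \ref{samplingLemma} with $\delta=\eps/\kappa$ to the vector whose entries form an orthonormal basis of $V$. With probability at least $9/10$,
\begin{equation}\label{embeddingEquation}
(1-\eps)\|f\|_2^2\leq\frac1N\sum_tf(x_t)^2\leq(1+\eps)\|f\|_2^2\qquad\textrm{for all }f\in V.
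\end{equation}
This basis is needed only in the analysis. The algorithm simply forms
$$
Q(c)=\frac1N\sum_t\big(g(u_c(x_t))-y(x_t)\big)^2.
$$
Up to here it has made $n^d\poly(m/\eps)$ queries and used time $n^{d+1}\poly(m/\eps)$.

The polynomial $Q$ has degree at most $2D$ in $\poly(m/\eps)$ variables, and its coefficients have bit length $\poly(m/\eps)(L+\log n)$. By binary search on a threshold in $[0,Q(0)+1]$, Fact \ref{solverFact} yields a rational $\hat c$ with $Q(\hat c)\leq\inf Q+\eta^2/2$ within the stated time. The algorithm returns $\hat u=u_{\hat c}$. With probability at least $4/5$, both \eqref{embeddingEquation} and the conclusion of Proposition \ref{structureProp} hold. In that case
$$
\|g(\hat u)-y\|_2^2\leq\frac{(1+\eps)^3\opt(y)^2+\eta^2/2}{1-\eps}\leq(1+O(\eps))\opt(y)^2+\eta^2,
$$
and taking square roots finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wideTheorem}]
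We proceed as above, but in place of minimizing $Q$ we minimize $\sum_t(f(x_t)-y(x_t))^2$ over all $f\in W_D$. This is a linear least squares problem of size $\poly(m/\eps)$. Its solution is a polynomial of degree at most $D$ in the forms of $K_X$. Since $W_D$ contains every $g(u_c)$, Proposition \ref{structureProp} and \eqref{embeddingEquation} bound the error by $(1+O(\eps))\opt(y)$.

For a weighted sum of $e$-th powers we may assume that $de\leq D$, by enlarging the constant $D$. We then minimize over the span of $\{p^e:p\in W_d\}$, which is a subspace of $W_D$ that still contains every $g(u_c)$. Let $p_1,p_2,\ldots$ be the list spanning $W_d$. By the polarization identity, this subspace is spanned by the $\poly(m/\eps)$ powers $(p_{i_1}+\cdots+p_{i_r})^e$ with $r\leq e$, where indices may repeat. The solution thus has the required form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{learningCorollary}]
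Let $y^*$ be the orthogonal projection of $\E[\ell\mid x]$ onto $P_D$. For every admissible $u$,
\begin{equation}\label{PythagorasEquation}
\E[(g(u(x))-\ell)^2]=\E[(y^*(x)-\ell)^2]+\|g(u)-y^*\|_2^2.
\end{equation}
If $\phi\in P_D$ is a normalized Hermite polynomial, then $\E[\ell^2\phi(x)^2]=O(1)$ by Cauchy--Schwarz and Fact \ref{hyperFact}. We estimate each coefficient $\E[\ell\phi(x)]$ of $y^*$ by its average over $O(n^D/\eta^2)$ examples and round the result. With probability at least $0.99$ this gives a rational $y\in P_D$ with $\|y-y^*\|_2\leq\eta/4$. Running Theorem \ref{mainTheorem} on $y$ with additive error $\eta/4$ gives
$$
\|g(\hat u)-y^*\|_2\leq(1+\eps)(\opt(y^*)+\eta/4)+\eta/2\leq(1+\eps)\opt(y^*)+\eta.
$$
With \eqref{PythagorasEquation} this proves the first claim. In the setting of the second claim, $y^*=g(u^*)$ and $\opt(y^*)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{productTheorem}]
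Take all expectations under $\mu^n$. Since $\mu$ has infinite support and rational moments, we can choose $\nu$ to match the first $4D$ of them as before. The proofs of Lemma \ref{samplingLemma} and Proposition \ref{roughProp} used only three properties of the Gaussian, and each has a substitute.
\begin{itemize}
\item Fact \ref{hyperFact} holds under $\mu^n$ with a constant depending only on $\mu$, $p$ and $k$. This is hypercontractivity for the ensemble of orthonormal polynomials of $\mu$ of degree at most $k$ \cite[Section 3]{moo}.
\item If $H$ is defined using the monic orthogonal polynomials of $\mu$, then $H(h)-h\in P_{j-1}$, and $\|H(h)\|_2=O(\|h\|_B)$ by orthogonality.
\item We have $\E[\|\tau_x^jf\|_B^2]=O(\|f\|_2^2)$ for $f\in P_D$. Indeed, equivalence of norms in finite dimensions gives $\E_\mu[(p')^2]=O(\var_\mu(p))$ for univariate $p$ of degree at most $D$. Writing $\var_i$ for the variance in coordinate $i$, we get $\sum_i\|\partial_if\|_2^2=O(\sum_i\E[\var_i(f)])$. This is $O(\|f\|_2^2)$, because each term in the orthogonal expansion of $f$ involves at most $D$ coordinates. Now iterate $j$ times.
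\end{itemize}
We repeat the proof of Proposition \ref{structureProp} with $\eps=1/2$, taking $q'$ at each step to be the polynomial $a$ of Proposition \ref{roughProp}. The counts and failure probabilities obey the same bounds. There are $\poly(m)$ steps, and each multiplies the error by $O(1)$, for a total factor of $2^{\poly(m)}$. The proof of Theorem \ref{mainTheorem} then applies with this factor.
\end{proof}

\section{Conclusions and Further Work}\label{conclusionsSec}

We have shown that every hierarchical polynomial model of constant size can be learned properly and agnostically under the Gaussian distribution in polynomial time. Three limitations of the result suggest further questions.

The first is quantitative. The degree $D$ must be constant, and the number of points in Proposition \ref{structureProp} is a polynomial in $m/\eps$ of degree $O(d)^d$. This growth comes from treating every lower degree form that we create as a new unknown. It would be interesting to know whether a number of features nearly linear in $m$ suffices in Theorem \ref{wideTheorem}.

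The second concerns random examples. Theorem \ref{mainTheorem} uses about $n^d$ queries, but Corollary \ref{learningCorollary} first learns all of $y^*$ and so uses about $n^D$ examples. We do not know the best exponent that an efficient agnostic learner can achieve.

The third is the choice of distribution. Lemma \ref{independenceLemma} relies on Gaussian integration by parts, and we have not obtained a factor of $1+\eps$ for other product distributions. The uniform distribution on $\{-1,1\}^n$ is not covered at all. There a polynomial can vanish on the support while its Taylor forms are large, so even Proposition \ref{roughProp} would need a replacement.

\end{document}
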